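\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\bE}{\mathbf E}
\newcommand{\Q}{\mathsf Q}
\newcommand{\w}{\mathsf w}
\newcommand{\cO}{\mathcal O}
\newcommand{\cJ}{\mathcal J}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!| #1|\!|\!|}
\title[Weak uniqueness with continuous coefficients]
{Weak uniqueness for the quasilinear stochastic heat equation: the Stroock--Varadhan regime}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
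We prove existence and uniqueness in law, up to explosion, for
$du=\partial_x(a(u)\partial_xu)\,dt+g(u)\,dW$ on the circle. Here $W$ is
space-time white noise, $a$ is any continuous positive function, and $g$ is
any continuous nonvanishing function. Neither coefficient needs a prescribed
modulus of continuity. This extends Han's theorem for constant $a$ and
H\"older $g$. A renormalization argument shows that certain expectations
remain convex along Dirac masses despite the nonlinear diffusion. This traps
every weak solution between two well-posed equations, and a dilation of space
closes the gap between them.
\end{abstract}
\maketitle

\section{Introduction}
On the circle $\T=\R/\mathbb Z$ consider the It\^o equation
\begin{equation}\label{eq:main}
 du=\partial_x\bigl(a(u)\partial_xu\bigr)\,dt+g(u)\,dW,\qquad u(0)=u_0,
\end{equation}
driven by space-time white noise $W$. The diffusion term means
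$\partial_x^2A(u)$, where $A(r)=\int_0^ra$.

The theorem of Stroock and Varadhan \cite{SV} says that a finite-dimensional
diffusion is determined in law by a continuous, positive definite covariance.
Han \cite{Han2} recently obtained a counterpart for \eqref{eq:main} when
$a\equiv1$ and $g$ is nondegenerate and H\"older continuous. His proof needs
the H\"older exponent to terminate an expansion, and it needs the linear
diffusion term to write that expansion. We remove both restrictions.

\begin{theorem}[Weak existence and uniqueness with continuous coefficients]\label{thm:main}
Let $a,g:\R\to\R$ be uniformly continuous, with
$\Lambda^{-1}\le a,|g|\le\Lambda$ for some $\Lambda$.
For every $u_0\in C(\T)$, equation \eqref{eq:main} has a weak solution with
continuous $C(\T)$ paths. For every $u_0\in L^2(\T)$, any two weak solutions
with continuous $L^2(\T)$ paths have the same law.
\end{theorem}

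The global bounds can be localized, and a measurable drift can be added.

\begin{theorem}[Local coefficients, measurable drift and stability]\label{thm:ext}
Let $I$ be an open interval, and let $a:I\to(0,\infty)$ and
$g:I\to\R\setminus\{0\}$ be continuous. Let
$b:[0,\infty)\times\T\times I\to\R$ be Borel and locally bounded. For
$u_0\in C(\T;I)$ consider weak solutions, with continuous $C(\T)$ paths, of
\[
 du=\bigl[\partial_x(a(u)\partial_xu)+b(t,x,u)\bigr]dt+g(u)\,dW .
\]
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item Let $K\subset I$ be a compact interval whose interior contains the range
of $u_0$. A solution exists up to the first time it touches $\partial K$, and
the law of the stopped path is unique.
\item Suppose $I=\R$, $\Lambda^{-1}\le a\le\Lambda$, and
$|g(r)|+|b(t,x,r)|\le C_T(1+|r|)$ for $t\le T$ and every $T$. Then the
solution is global.
\item For $b=0$ and coefficients as in Theorem~\ref{thm:main} with $\Lambda$
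fixed, the law depends continuously on $(a,g,u_0)$ under locally uniform
convergence.
\end{enumerate}
\end{theorem}

\subsection{Uniqueness and nonlinear diffusion}
For constant $a$, Mytnik and Perkins \cite{MP} proved pathwise uniqueness when
$g$ is H\"older of order above $3/4$. Li, Xiong and Yang \cite{LXY} reached the
endpoint. Below $3/4$ a vanishing coefficient can destroy uniqueness in law
\cite{MMP}. Under nondegeneracy, Bass and Perkins \cite{BP} treated coefficients
that depend on smooth averages of the solution. Han treated pointwise
coefficients, first of order above $2/3$ \cite{Han1} and then of any positive
order \cite{Han2}. The latter result is the starting point of this paper.

Constant $a$ also allows one to compare equations with ordered noise
coefficients. Cox, Fleischmann and Greven \cite{CFG} did this for interacting
diffusions, using a cone of convex functions that a linear drift preserves.
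Versions for the heat equation are in \cite{JKM,CK}. The recent preprints
\cite{N1,N2,N3} study uniqueness for constant $a$ further. The first treats
power coefficients by comparison with lattice diffusions, and the second treats
degenerate concave coefficients. We claim no priority for constant $a$. The
contribution here is the nonlinear diffusion term, for which that cone of
convex functions is not available.

For nonconstant $a$, Otto and Weber \cite{OW1,OW2} studied regularity with
additive noise. Regularity structures give a solution theory for sufficiently
smooth coefficients \cite{GH,BGN}. Monotone operator theory applies when $g$ is
Lipschitz; see \cite{LR} and \cite[Section~4.1]{BGN}. Dareiotis, Gerencs\'er
and Gess \cite{DGG} constructed martingale solutions of porous medium equations
with white noise. We know of no published uniqueness theorem for
\eqref{eq:main} with nonconstant $a$ and non-Lipschitz $g$.

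\subsection{Beyond the autonomous divergence-form equation}
Equation \eqref{eq:main} is a normal form for the scalar quasilinear KPZ
equation
\[
 \partial_th=\nu(h)\partial_x^2h+f(h)(\partial_xh)^2+\sigma(h)\dot W .
\]
Indeed, put $u=\Theta(h)$ with $\Theta'=\nu^{-1}\exp\int f/\nu$. The formal
chain rule gives \eqref{eq:main} with $a=\nu\circ\Theta^{-1}$ and
$g=(\Theta'\sigma)\circ\Theta^{-1}$. Theorem~\ref{thm:ext} therefore defines a
local Cole--Hopf solution, unique in law, for all continuous positive
$\nu,\sigma$ and locally integrable $f$. We do not study renormalized
approximations of this solution.

The proof uses $L^1$ contraction and dilation invariance. It does not cover
systems, or coefficients $a,g$ that also depend on $(t,x)$.

\subsection{Main ideas of the proof}
\subsubsection{Trapping a solution between two well-posed equations}
Choose a Lipschitz $g_\delta$ with $g_\delta^2\le g^2\le g_\delta^2+\delta$.
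Any weak solution then solves the $g_\delta$ equation with a little extra
noise. White noise is a superposition of small centered multiples of Dirac
masses. Extra noise therefore raises any expectation that is convex along
Dirac masses as a function of the starting state.

We prove this convexity for the squared total mass $\Q(u)=\ip{u,1}^2$ and for
its small Lipschitz perturbations, over a time short enough that the
coefficients vary little. The effect of the extra noise on every Lipschitz
observable is then bounded by its effect on $\Q$.

\subsubsection{Why convexity survives at small scales}
A typical fluctuation on an interval of length $\ell$ has mass $\ell^{3/2}$.
Under such a perturbation, we expand the expectation as a linear term, plus
$c_\ell$ times the squared mass, plus an error. The linear term may be large.
It has no effect, because the diffusion conserves mass and first moment.

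From one scale to the next, Gaussian smoothing contracts the error and
multiplies $c_\ell$ by a factor close to one. With continuous coefficients we
cannot bound the product of these factors, but we can keep its sign. The
iteration follows the pattern of large-scale regularity theory \cite{AL}, with
an invariant cone in place of a summable error. Very small masses are treated
by a coupling in which they tend to die out, as in the fractional moment method
for directed polymers \cite{CSY}.

\subsubsection{Closing the gap by dilation}
It remains to compare the noise variances $g_\delta^2$ and $\theta g_\delta^2$
as $\theta\to1$. A dilation of space turns one into the other, whatever the
regularity of $g_\delta$. It changes the length of the circle, but over a short
time $\tau$ this costs only $e^{-c/\sqrt\tau}$. By $L^1$ contraction the errors
of successive time blocks add, and their sum vanishes with $\tau$.

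\section{Solution framework and a priori estimates}
\subsection{State space and regular equations}
A \emph{weak solution} of \eqref{eq:main} is an adapted process on a filtered
space carrying a white noise $W$, such that for smooth $\varphi$
\[
 \ip{u_t,\varphi}=\ip{u_0,\varphi}+\int_0^t\ip{A(u_r),\varphi''}\,dr
 +\int_0^t\ip{g(u_r)\varphi,dW_r}.
\]
Since $g\ne0$, the noise can be recovered from the martingale part of $u$.
Weak solutions are thus the solutions of a martingale problem. In particular,
the conditional law of the future given the past is almost surely the law of a
weak solution.

For $N\ge1$ let $\T_N=\R/N\mathbb Z$ and $H=H^{-1}(\T_N)$. A \emph{measure}
means a finite signed measure. Measures belong to $H$, and $\|v\|_1$ is the
total variation of $v$. Weighted total variations are infinite on other
elements of $H$, and are lower semicontinuous. We write $|x|$ for the distance
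to $0$ and $\ip x=1+|x|$. A weight is \emph{admissible} if it is comparable to
a smooth $\rho>0$ with $|\rho'|+|\rho''|\le C\rho$. The weights
$e^{c|\cdot-x|}$ and $\ip{\cdot-x}^c$, $c\in\R$, are admissible uniformly in
$N$ and $x$.

\begin{definition}[Regular and flat equations]
An equation on $\T_N$,
\begin{equation}\label{eq:reg}
 du=\partial_x^2A(t,x,u)\,dt+g(t,x,u)\,dW+d\Gamma_t,
\end{equation}
is \emph{regular} if the following hold. The functions $A,g$ are Borel, and
$A(\cdot,\cdot,0)$ is bounded. In the last variable $r$, $A$ is $C^1$ and $g$
is uniformly Lipschitz, with $\Lambda^{-1}\le\partial_rA,g\le\Lambda$. The
forcing $\Gamma$ is a deterministic right-continuous step function in $H$ with
finitely many jumps, called \emph{impulses}.

The equation is \emph{$\epsilon$-flat} if also $N\ge20$ is an integer, and each
of $\partial_rA$ and $g$ oscillates by at most $\epsilon$ on every set
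$[0,\infty)\times[x,x+1]\times\R$.
\end{definition}

Unless stated otherwise, constants depend on $\Lambda$ but not on $N$,
$\Gamma$ or the Lipschitz constant of $g$.

For $\lambda\ge1$ give $H$ the norm
$\|v\|_\lambda^2=\ip{v,(\lambda-\partial_x^2)^{-1}v}$. Multiplication by $f$,
as a map $L^2\to H$, has Hilbert--Schmidt norm at most
$C\lambda^{-1/4}\|f\|_2$. For large $\lambda$, a regular equation is therefore
weakly monotone and coercive in the triple $L^2\subset H\subset H^{-2}$. By
\cite[Theorem~4.2.4 and Section~4.3]{LR}, it has a unique strong solution from
each state in $H$. This solution is square integrable in $(\omega,t,x)$, is
Markov, and depends continuously on the starting state. Its $H$ norm has all
moments because $g$ is bounded. Existence and uniqueness persist if $g$ is
vector valued or is set to zero on an interval, or if a bounded predictable
noise or a Lipschitz drift is added.

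The \emph{zoom} by an integer $L$ is
$\hat u_t(y)=L^{1/2}u_{t/L^2}(y/L)$. It maps regular equations on $\T_N$ to
regular equations on $\T_{LN}$, and it preserves $\epsilon$-flatness. Moreover
\begin{equation}\label{eq:zoom}
 \|\hat v\|_1=L^{3/2}\|v\|_1,\qquad \Q(\hat u)=L^3\Q(u),
 \qquad\text{where }\Q(u)=\ip{u,1}^2 .
\end{equation}

\subsection{Energy, contraction and H\"older bounds}
These estimates use standard methods and are proved in the appendix.
Differences of solutions satisfy
\begin{equation}\label{eq:lin}
 dD=\bigl[\partial_x^2(\mathsf aD+\mathsf e)+\mathsf b\bigr]dt+\mathsf c\cdot dW,
 \qquad \Lambda^{-1}\le\mathsf a\le\Lambda,\quad s\le t\le3 .
\end{equation}
Here $W$ has finitely many components and the coefficients are predictable.
The process $D$ is continuous in $H$, and $D,\mathsf e,\mathsf b,\mathsf c$ are
square integrable in $(\omega,t,x)$.

\begin{lemma}[Energy and Kato inequalities]\label{lem:lin}
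\leavevmode
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item For admissible $\rho$ and stopping times $\sigma\in[s,3]$,
\[
 \E\int_s^\sigma\|\rho D\|_2^2\,dt\le C\,\E\|\rho D_s\|_H^2
 +C\,\E\int_s^\sigma\bigl(\|\rho\mathsf e\|_2^2+\|\rho\mathsf b\|_2^2
 +\|\rho\mathsf c\|_2^2\bigr)dt ,
\]
where $\rho$ is taken smooth in the initial term.
If $|\mathsf c|\le C_*|D|+\mathsf c_0$, then $\mathsf c$ may be replaced by
$\mathsf c_0$, with $C$ depending on $C_*$.
\item Suppose \eqref{eq:lin} holds on an open set $O\subset\T_N$ with
$\mathsf e=0$ and $|\mathsf c|\le C_*|D|$ for some $C_*$, and that $D_s$ is a
measure. For smooth $\rho\ge0$ compactly supported in $O$ and each $t$, almost
surely
\[
 \ip{\rho,|D_t|}\le\ip{\rho,|D_s|}
 +\int_s^t\bigl(\ip{\rho''\mathsf a,|D|}+\ip{\rho,|\mathsf b|}\bigr)dr
 +\int_s^t\ip{\rho\operatorname{sgn}(D)\mathsf c,dW}.
\]
\end{enumerate}
\end{lemma}

\begin{corollary}[Differences of solutions]\label{cor:diff}
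Let $\mathsf e=0$ and $|\mathsf c|\le\min(C_*|D|,2\Lambda)$, and let $D_s=v$ be
a deterministic measure. The constants below do not depend on $C_*$.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item If $\mathsf b=0$ and $\rho$ is admissible, then
\begin{gather}
 \E\ip{\rho,|D_t|}\le C\ip{\rho,|v|},\qquad \E\|D_t\|_1\le\|v\|_1,\label{eq:L1}\\
 \E\Bigl(\int_s^3\bigl(\|\rho\mathsf c\|_2^2+\|\rho D\|_2^2\bigr)dt\Bigr)^{1/4}
 \le C\ip{\rho,|v|}^{1/2}.\label{eq:frac}
\end{gather}
If also $v\ge0$, then $D\ge0$.
\item If $v$ is supported in $[x-1,x+1]$, $\|v\|_1\le1$ and
$|\mathsf b_t(y)|\le Ce^{-|y-x|^2/C}$, then
$\E\ip{e^{c|\cdot-x|},|D_t|}^6\le C_c$ for every $c$.
\end{enumerate}
\end{corollary}

Let $\|\cdot\|_{\mu;[s,T]}$ be the parabolic $\mu$-H\"older norm on
$[s,T]\times\T$ and $\|\cdot\|_\mu$ the H\"older norm on $\T$. Both include the
supremum.

\begin{lemma}[H\"older continuity]\label{lem:holder}
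There is $\mu=\mu(\Lambda)\in(0,1/2)$ with the following property. Let $A$
depend only on $r$, with $A(0)=0$ and $\Lambda^{-1}\le A'\le\Lambda$. Let $u$
have paths in $L^2([0,T]\times\T)$ and solve
$du=[\partial_x^2A(u)+\mathsf b]dt+\mathsf c\cdot dW$, with
$\mathsf b,\mathsf c$ bounded. Let $Z$ solve the linear heat equation with the
same forcing and initial state. Then
\begin{equation}\label{eq:pathwise}
 \|u\|_{\mu;[0,t]}\le C_T\|Z\|_{\mu;[0,t]},\qquad t\le T .
\end{equation}
If $\mathsf b=0$ and $|\mathsf c|\le\Lambda$, then for $p\ge1$ and $s>0$,
\begin{equation}\label{eq:holder}
 \E\|u\|_{\mu;[0,T]}^p\le C_{p,T}(1+\|u_0\|_\mu)^p,\qquad
 \E\|u\|_{\mu;[s,T]}^p\le C_{p,s,T}(1+\|u_0\|_2)^p .
\end{equation}
\end{lemma}

\section{Convexity along Dirac masses and comparison of noises}
We state the convexity theorem, the comparison that it implies, and the
renormalization step on which both rest. That step is proved in
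Section~\ref{sec:step}.

\subsection{Main results}
Put $\Delta_vF(u)=F(u+v)-F(u)$. A \emph{test family} is a Borel function
$(t,u)\mapsto\Psi_t(u)$ bounded by a multiple of $1+\|u\|_H^2$.

\begin{theorem}[Convexity along Dirac masses]\label{thm:convex}
There are $\epsilon,c_0>0$, depending only on $\Lambda$, such that the
following holds for every $\epsilon$-flat equation on $\T_N$. Let $\Psi$ be a
bounded test family, continuous in $u$, with
$|\Delta_v\Psi_t|\le c_0N^{-1}\|v\|_1$. Put
\[
 \Phi_s(u)=\int_2^3\E_{s,u}\bigl[\Q(u_t)+\Psi_t(u_t)\bigr]dt .
\]
Then $r\mapsto\Phi_s(u+r\delta_x)$ is convex for all $s\in[0,1]$, $u\in H$ and
$x\in\T_N$.
\end{theorem}

Fix an initial state and let $(W,W')$ be a two-component white noise. For
bounded predictable $\gamma$, let $u^\gamma$ solve \eqref{eq:reg} with the
extra term $1_{\{t\le1\}}\gamma\,dW'$. Write
$\cJ_\Psi[u]=\int_2^3\E\Psi_t(u_t)\,dt$.

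\begin{corollary}[Comparison of noises]\label{cor:compare}
In the setting of Theorem~\ref{thm:convex}, let $|\gamma|\le\bar\gamma$ with
$\bar\gamma$ constant. Then
\[
 \bigl|\cJ_\Psi[u^\gamma]-\cJ_\Psi[u^0]\bigr|
 \le\cJ_\Q[u^\gamma]-\cJ_\Q[u^0]\le\cJ_\Q[u^{\bar\gamma}]-\cJ_\Q[u^0].
\]
\end{corollary}

The renormalization acts on test families with the following seminorm. It
ignores linear terms whose slope is affine in space.

\begin{definition}[Local seminorms]
Set $\alpha=1/100$. Let $B_x$ be the set of nonzero measures $v$ supported in
$[x-5,x+5]$ with $\|v\|_1\le2$. Define
\[
 [F]_\beta(x,u)=\inf_{\ell}\sup_{v\in B_x}
 \frac{|\Delta_vF(u)-\ip{\ell,v}|}{\|v\|_1^\beta},
\]
where $\ell$ ranges over affine functions on $[x-5,x+5]$. Fix a reference state
$u_\star\in H$, and let $U$ be the solution from $(0,u_\star)$. Put
\[
 \|w\|_{x,*}=\int\ip{y-x}^{-5/4}d|w|(y),\quad
 V(t,u)=1+\E\|u-U_t\|_{0,*},\quad
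 \w(t,x,u)=\ip xV(t,u)^\alpha .
\]
Let $\tn\Psi$ be the least $K$ such that
\begin{equation}\label{eq:norm}
 [\Psi_t]_{2\alpha}(x,u)\le K\w(t,x,u),\qquad
 [\Delta_w\Psi_t]_\alpha(x,u)\le K\w(t,x,u)\|w\|_{x,*}^\alpha
\end{equation}
for all $t\in[0,3]$, all $x$, all measures $w$, and all $u$ with
$V(t,u)<\infty$.
\end{definition}

The second bound limits the dependence of the local expansion on the distant
part of the field. Note that $[\Delta_w\Q]_\alpha=0$ and $\tn\Q\le4$.

Let $J\subset[1,3]$ be an interval of length one and $L\ge10$ an integer. For
$s\le3L^{-2}$ put
\begin{equation}\label{eq:T}
 \mathcal P\Psi(s,u)=\int_J\E_{s,u}\Psi_t(u_t)\,dt,\qquad
 (\mathcal T\Psi)_{L^2s}(\hat u)=L^3\,\mathcal P\Psi(s,u).
\end{equation}
Then $\mathcal T\Psi$ is a test family for the zoomed equation. Its seminorm is
taken with reference state $\hat u_\star$.

\begin{proposition}[One renormalization step]\label{prop:step}
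There is $C_0=C_0(\Lambda)$, and for each $\eta>0$ there are $L$ and $\epsilon$
depending only on $\Lambda$ and $\eta$, with the following property. For every
$\epsilon$-flat equation, every $u_\star$ and every $J$, there is a linear
functional $q_\star$ on test families of finite seminorm such that
\[
 q_\star(\Q)=1,\qquad |q_\star(\Psi)|\le C_0\tn\Psi,\qquad
 \tn{\mathcal T\Psi-q_\star(\Psi)\Q}\le\eta\tn\Psi .
\]
\end{proposition}

\subsection{Proofs of convexity and comparison}
\begin{proof}[Proof of Theorem~\ref{thm:convex}]
Put $\kappa=1/(2C_0+2)$, and take $L,\epsilon$ from
Proposition~\ref{prop:step} with $\eta=\kappa/10$. Say that a test family $\Xi$
lies in the \emph{cone} if $\tn{\Xi-c\Q}\le\kappa c$ for some $c>0$. In that
case $c'=q_\star(\Xi)\ge c/2$, and
\[
 \tn{\mathcal T\Xi-c'\Q}\le5\eta c\le\kappa c' .
\]
So $\mathcal T$ preserves the cone.

Translate time and space so that the given $(s,x)$ is $(0,0)$, and let
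$u_\star$ be arbitrary. The averaging interval becomes some $J\subset[1,3]$.
We have
$|\Delta_v\Delta_w\Psi_t|\le2c_0N^{-1}\min(\|v\|_1,\|w\|_1)$ and
$\|w\|_1\le N^{5/4}\|w\|_{x,*}$. Hence $\tn\Psi\le4c_0$, and $\Q+\Psi$ lies in
the cone if $c_0=\kappa/4$.

Apply $\mathcal T$ once with this $J$, and then $n-1$ times with $J=[1,2]$. By
the Markov property, the result at time zero is $L^{3n}\Phi_s$ in zoomed
variables. It lies in the cone with some constant $c_n$. Since the weight at
$(0,0,u_\star)$ equals one, \eqref{eq:norm} with $v=\pm\delta_0$ gives
\[
 \Phi_s(u_\star+r_n\delta_x)+\Phi_s(u_\star-r_n\delta_x)-2\Phi_s(u_\star)
 \ge2(1-\kappa)c_nL^{-3n}>0,\qquad r_n=L^{-3n/2}.
\]
This holds for every $u_\star$ and $n$. As $\Phi_s$ is continuous, it is convex
in the direction $\delta_x$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:compare}]
It suffices to prove
$\cJ_\Xi[u^0]\le\cJ_\Xi[u^\gamma]\le\cJ_\Xi[u^{\bar\gamma}]$ for
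$\Xi=\Q\pm\Psi$.

\emph{Replace the extra noise by impulses.}
Divide $[0,1]\times\T_N$ into grid rectangles
$\mathcal R_i=(t_i',t_i]\times I_i$, numbered with $t_i$ nondecreasing, and
pick $x_i\in I_i$. Choose $\mathcal F_{t_i'}$-measurable
$\gamma_i\in[-\bar\gamma,\bar\gamma]$ so that
$\sum_i\gamma_i1_{\mathcal R_i}\to\gamma$ in $L^2$ as the mesh tends to zero.
Replace $\gamma\,dW'$ by the impulses $\gamma_iW'(\mathcal R_i)\delta_{x_i}$ at
times $t_i$.

Let $z$ solve the linear heat equation from zero, driven by the difference of
the two forcings. The heat kernel issued from $(r,y)$ is continuous in $(r,y)$
as an element of $L^2([0,3]\times\T_N)$. It\^o's isometry therefore gives
$\E\int_0^3\|z\|_2^2\,dt\to0$. The difference of the two solutions, minus $z$,
solves \eqref{eq:lin} with $\mathsf e=(\mathsf a-1)z$ and
$|\mathsf c|\le C_*(|D|+|z|)$. By Lemma~\ref{lem:lin}(i), the solutions with
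impulses converge to $u^\gamma$ in $L^2(\omega,t,x)$. Their values of $\cJ_\Xi$
converge too.

\emph{Change the impulses one at a time.}
Replace $\gamma_i$ by $\bar\gamma$, beginning with the last index. At step $i$,
condition on $\gamma_i$, on the state just before impulse $i$, and on the later
impulses. These data, the variable $W'(\mathcal R_i)$, and the noise $W$ after
$t_i$ are independent. The later impulses now act as a deterministic forcing.
So by Theorem~\ref{thm:convex}, the conditional payoff is convex in the size of
impulse $i$. Raising the variance of this centered Gaussian impulse cannot
lower its expectation. This proves the upper bound. Replacing each $\gamma_i$
by zero in the same way proves the lower bound.
\end{proof}

\section{Estimates for one renormalization step}\label{sec:step}
We prove Proposition~\ref{prop:step}. In this section the equation is
$\epsilon$-flat with $\epsilon\le1$, and constants do not depend on $L$ or
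$\epsilon$.

\subsection{Slopes and remainders}
Fix an even smooth probability density $\phi$ supported in $[-1,1]$, and put
$\phi_z=\phi(\cdot-z)$. The \emph{slope} and \emph{remainder} of a function $F$
on $H$ are
\[
 p(u)(y)=\int\phi(y-z)\Delta_{\phi_z}F(u)\,dz,\qquad
 R(u;v)=\Delta_vF(u)-\ip{p(u),v}.
\]
They satisfy
\begin{equation}\label{eq:cocycle}
 R(u;v+v')-R(u;v)=R(u+v;v')+\ip{p(u+v)-p(u),v'}.
\end{equation}
Put $\|v\|_x=\ip{e^{|\cdot-x|},|v|}$ and $n_x(v)=\ip{e^{|\cdot-x|/3},|v|}$. Then
\begin{equation}\label{eq:interp}
 \|v\|_1\le n_x(v)\le\|v\|_x,\qquad n_x(v)^2\le C\|v\|_x\|v\|_{x,*}.
\end{equation}

\begin{lemma}[From local to general perturbations]\label{lem:chain}
Let $\beta\in\{\alpha,2\alpha\}$. Suppose that
$[F]_\beta(y,u+v)\le\omega\ip{y-x}^2(1+\|v\|_1)^\alpha$ for all $y$ and all
measures $v$. Then, with $n=n_x(v)$ and $i=0,1$,
\begin{align}
 |\partial_y^2p(u)(y)|&\le C\omega\ip{y-x}^2,\label{eq:p2}\\
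 |\partial_y^i(p(u+v)-p(u))(y)|&\le C\omega\ip{y-x}^4n^\beta(1+n),\label{eq:dp}\\
 |R(u;v)|&\le C\omega\,n^\beta(1+n)^2.\label{eq:R}
\end{align}
\end{lemma}
\begin{proof}
Take $x=0$. Let $\tilde u$ differ from $u$ by a measure, and put
$\tilde\omega=\omega(1+\|\tilde u-u\|_1)^\alpha$. Let $\ell$ be a nearly
optimal affine function for $[F]_\beta(y,\tilde u)$. For $|z-y|\le4$ we have
$\ip{\ell,\phi_z}=\ell(z)$. Hence $p(\tilde u)-\ell$ has $C^2$ norm at most
$C\tilde\omega\ip y^2$ on $[y-3,y+3]$. This proves \eqref{eq:p2} at $\tilde u$.
It also gives
\begin{equation}\label{eq:elem}
 |R(\tilde u;v)|\le C\tilde\omega\ip y^2\|v\|_1^\beta
 \quad\text{if }\operatorname{supp}v\subset[y-3,y+3],\ \|v\|_1\le2 .
\end{equation}

For $|z-y|\le2$, apply \eqref{eq:elem} to $\phi_y$, $\phi_z$ and their sum.
This gives
$|\Delta_{\phi_y}\Delta_{\phi_z}F(\tilde u)|\le C\tilde\omega\ip y^2$. So the
function $p(\tilde u+\phi_y)-p(\tilde u)$ and its derivative obey the same
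bound at $y$. Integrating \eqref{eq:p2} twice, this function is at most
$C\tilde\omega\ip y^4\ip z^4$ at any point $z$.

Now let $v$ be supported in $[z,z+1]$ with $\|v\|_1\le1$. Then
\[
 \Delta_v\Delta_{\phi_y}F(\tilde u)=\ip{p(\tilde u+\phi_y)-p(\tilde u),v}
 +R(\tilde u+\phi_y;v)-R(\tilde u;v)
\]
is at most $C\tilde\omega\ip y^4\ip z^4\|v\|_1^\beta$. Convolution in $y$ gives
this bound for $p(\tilde u+v)-p(\tilde u)$ and its derivative.

For general $v$, restrict to the cells $[j,j+1)$. Split each restriction, of
mass $v_j$, into $\lceil v_j\rceil$ equal pieces. Since $v_j\le ne^{-|j|/3}$,
\[
 \sum_{\text{pieces}}\ip j^4\|\text{piece}\|_1^\beta\le C(n^\beta+n).
\]
Add the pieces one at a time, noting that $\tilde\omega\le\omega(1+n)^\alpha$
throughout. This proves \eqref{eq:dp}. With \eqref{eq:cocycle} and
\eqref{eq:elem}, the same summation proves \eqref{eq:R}.
\end{proof}

From now on $\tn\Psi\le1$, and $p,R$ belong to $F=\Psi_t$. The lemma applies to
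$\Psi_t$ with $\beta=2\alpha$ and $\omega=\w(t,x,u)$. It also applies to
$\Delta_w\Psi_t$, with $\beta=\alpha$ and
$\omega=\w(t,x,u)\|w\|_{x,*}^\alpha$. The second application bounds the changes
of $p$ and $R$ when the base point moves by $w$.

\subsection{Averaged errors and the martingale term}
Fix $s\le3L^{-2}$, a point $x$, a state $u$ with $V(s,u)<\infty$, and a measure
$w$. Put $\w=\w(s,x,u)$ and $d=\|w\|_{x,*}$. Let $u_t$ be the solution from
$(s,u)$. For any object built from $u$, a prime denotes the same object built
from $u+w$ with the same noise. We write
\[
 X=\cO(\kappa_0,\kappa_1)\quad\text{if}\quad
 |X|\le C\w\kappa_0\ \text{ and }\ |X'-X|\le C\w\kappa_1d^\alpha ,
\]
and $\cO(\kappa)=\cO(\kappa,\kappa)$. Let $\bE$ denote expectation together
with the average over $t\in J$. With $\w_t=\w(t,x,u_t)$ we have
\begin{equation}\label{eq:weights}
 \bE\,\w_t^{1/\alpha}\le C\w^{1/\alpha},\qquad \bE\|u_t'-u_t\|_{x,*}\le Cd .
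\end{equation}
The second bound is \eqref{eq:L1}. For the first, drive $U$ and $u_t$ by the
same noise after time $s$. Then $\E\|u_t-U_t\|_{0,*}\le CV(s,u)$ by
\eqref{eq:L1}. For an independent copy $\tilde U$ of $U$,
Lemma~\ref{lem:lin}(i) bounds $\bE\int_j^{j+1}|U_t-\tilde U_t|$ uniformly in
$j$. So $\bE\|U_t-\tilde U_t\|_{0,*}\le C$, and $\bE V(t,u_t)\le CV(s,u)$.

Call a random measure $Z_t$ \emph{$\kappa$-small} if
\[
 \bE(\|Z_t\|_x+\|Z_t'\|_x)^6\le C,\quad
 \bE(\|Z_t\|_x+\|Z_t'\|_x)^{1/4}\le C\kappa^{1/4},\quad
 \bE\|Z_t'-Z_t\|_{x,*}^{1/4}\le Cd^{1/4}.
\]

\begin{lemma}[Small perturbations]\label{lem:small}
Let $\psi_t$ be a deterministic measure, not depending on $u$, with
$\|\psi_t\|_x\le C$. Let $G(u;Z)$ be either $R(u;\psi_t+Z)-R(u;\psi_t)$ or
$\ip{\partial_y^2p(u),Z}$. If $Z_t$ is $\kappa$-small, then
$\bE G(u_t;Z_t)=\cO(\kappa^{2\alpha},\kappa^\alpha)$.
\end{lemma}
\begin{proof}
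Put $S=\|Z_t\|_x+\|Z_t'\|_x$. The two applications of Lemma~\ref{lem:chain},
together with \eqref{eq:cocycle}, give
\begin{align*}
 |G(u_t;Z_t)|&\le C\w_tS^{2\alpha}(1+S)^3,\\
 |G(u_t';Z_t')-G(u_t;Z_t')|&\le C\w_t\|u_t'-u_t\|_{x,*}^\alpha S^\alpha(1+S)^3,\\
 |G(u_t;Z_t')-G(u_t;Z_t)|&\le C\w_t\,n_x(Z_t'-Z_t)^{2\alpha}(1+S)^3 .
\end{align*}
By \eqref{eq:interp},
$n_x(Z_t'-Z_t)^{2\alpha}\le C\|Z_t'-Z_t\|_{x,*}^\alpha S^\alpha$. Use
\eqref{eq:weights} and H\"older's inequality, which applies because
$9\alpha+\frac12<1$.
\end{proof}

We will use a family of couplings. For $\lambda\ge0$, replace $g\,dW$ by
\begin{equation}\label{eq:rot}
 g(t,y,u)\bigl(\cos(\lambda u)\,dW^1+\sin(\lambda u)\,dW^2\bigr).
\end{equation}
By L\'evy's characterization, the law of each single solution does not depend
on $\lambda$. The bounds \eqref{eq:weights} and Lemma~\ref{lem:small} hold
uniformly in $\lambda$.

Let $v$ be supported in $[x-1,x+1]$, with $m=\|v\|_1\in(0,1]$. Let $u_t+D_t$ be
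the solution from $u+v$. Then $D$ solves \eqref{eq:lin} with
$\mathsf e=\mathsf b=0$, and
\begin{equation}\label{eq:basic}
 \Delta_v\mathcal P\Psi(s,u)=\bE\ip{p(u_t),D_t}+\bE R(u_t;D_t).
\end{equation}
Put $M_t=\int_s^t\mathsf c\cdot dW\in H$. The seminorm does not control the
size of $p$, so the pairing with $M_t$ needs a cancellation.

\begin{lemma}[The martingale term]\label{lem:mart}
For every $\lambda$, $\bE\ip{p(u_t),M_t}=\cO(m^{1/16})$. For $\lambda=0$ it is
also $\cO(\epsilon^{1/4})$.
\end{lemma}
\begin{proof}
Let $I_j=[x+j,x+j+1)$ for $j\in\mathbb Z/N\mathbb Z$, and let $M^j$ be the part
of $M$ driven by the noise in $I_j$.

\emph{Size of the pieces.}
The variable $Q_j=\int_s^3\int_{I_j}|\mathsf c|^2$ is bounded. Hence
\[
 \E\|M^j_t\|_H^4\le C\E Q_j^2\le C\E Q_j^{1/4}.
\]
By \eqref{eq:frac} with weight $e^{16|\cdot-x|}$, the $L^4(\Omega;H)$ norm of
$M^j_t$ is at most $Cm^{1/8}e^{-2|j|}$. If $\lambda=0$ it is also at most
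$C\epsilon$, since $|\mathsf c|\le\epsilon$. Put $\kappa=m^{1/8}$ for the first
assertion and $\kappa=\epsilon^{1/2}$ for the second. Then the norms of $M^j_t$
and $(M^j_t)'$ are at most $C\kappa e^{-|j|}$.

Next, $\mathsf c'-\mathsf c$ is the difference of two noise coefficients. Each
belongs to a pair of solutions whose starting states differ by $w$. So
\eqref{eq:frac} bounds the norm of $(M^j_t)'-M^j_t$ by
$C\ip j\min(1,d)^{1/8}$. Taking a geometric mean,
\begin{equation}\label{eq:dM}
 \|(M^j_t)'-M^j_t\|_{L^4(\Omega;H)}\le C\ip j\kappa^{1/2}e^{-|j|/2}d^\alpha .
\end{equation}

\emph{Switching off one cell.}
Let $u_t+D^j_t$ be the solution from $(s,u)$ with $g$ set to zero on $I_j$. It
is a function of the noise outside $I_j$. Given all of that noise, $M^j_t$ has
mean zero. Thus
\begin{equation}\label{eq:strips}
 \bE\ip{p(u_t),M_t}=\sum_j\bE\ip{p(u_t)-p(u_t+D^j_t),M^j_t}.
\end{equation}

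Lemma~\ref{lem:lin}(i) gives $\bE(\int_{I_i}|D^j_t|)^2\le C$ for all $i$, and
the same bound after integration over $[s,3]$. Apply Lemma~\ref{lem:lin}(ii)
with $\rho\asymp\chi e^{16|\cdot-x-j|}$, where $\chi$ vanishes near $I_j$ and
equals one at distance at least $1$ from it. The terms with derivatives of
$\chi$ are controlled by the preceding bound. Gronwall's inequality gives
$\bE\int_{I_i}|D^j_t|\le Ce^{-16|i-j|}$. Interpolating and summing over $i$,
\[
 \bE S_j^{7/4}\le C,\qquad S_j=1+\|D^j_t\|_{x+j}+\|(D^j_t)'\|_{x+j}.
\]
By \eqref{eq:L1} for the two equations,
$d_j=\|u_t'-u_t\|_{x,*}+\|(D^j_t)'-D^j_t\|_{x,*}$ satisfies $\bE d_j\le Cd$.

\emph{Summation.}
Use \eqref{eq:dp} with center $x+j$. The $j$th pairing in \eqref{eq:strips} is
at most $C\ip j\w_tS_j^{1+2\alpha}\|M^j_t\|_H$. To compare it with its primed
version, change the base point, then $D^j$, then $M^j$. With \eqref{eq:interp},
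the difference is at most
\[
 C\ip j^2\w_tS_j^{1+2\alpha}
 \bigl(d_j^\alpha\|(M^j_t)'\|_H+\|(M^j_t)'-M^j_t\|_H\bigr).
\]
The factor $S_j^{1+2\alpha}$ is bounded in $L^{3/2}$, and
$2\alpha+\frac23+\frac14<1$. H\"older's inequality, \eqref{eq:weights} and
\eqref{eq:dM} show that \eqref{eq:strips} is $\cO(\kappa^{1/2})$.
\end{proof}

\subsection{Perturbations of very small mass}
\begin{lemma}\label{lem:tiny}
$\Delta_v\mathcal P\Psi(s,u)=\ip{\bE p(u_t),v}+\cO(m^{3\alpha},m^{3\alpha/2})$.
\end{lemma}
\begin{proof}
Neither $\mathcal P\Psi$ nor $\bE p(u_t)$ depends on the coupling. Use
\eqref{eq:rot} with $\lambda=m^{-1/2}$. Then
$|\mathsf c|\ge\Lambda^{-1}|\sin(\lambda D)|$. Considering the cases
$\lambda|D|\le1$ and $\lambda|D|>1$ gives
\[
 |D|\le2\Lambda\lambda^{-1}|\mathsf c|+\lambda D^2 .
\]
By Cauchy--Schwarz and \eqref{eq:frac} with weight $e^{2|\cdot-x|}$,
\[
 \E\Bigl(\int_s^3\|D_t\|_x\,dt\Bigr)^{1/4}
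 \le C\bigl(\lambda^{-1/4}m^{1/4}+\lambda^{1/4}m^{1/2}\bigr)\le Cm^{3/8}.
\]
With Corollary~\ref{cor:diff}, this shows that $D_t$ and
$Y_t=\int_s^t\mathsf aD\,dr$ are $m^{3/2}$-small. For $Y'-Y$ we use that
$\mathsf aD=A(u+D)-A(u)$ and that $A$ is Lipschitz. Insert
$D_t=v+\partial_y^2Y_t+M_t$ in the first term of \eqref{eq:basic}. Lemmas
\ref{lem:small} and~\ref{lem:mart} give the claim, since $3\alpha<1/16$.
\end{proof}

\subsection{Gaussian smoothing}
Now let $v$ be supported in $[x-5/L,x+5/L]$, with $m\le2L^{-3/2}$. Put $x_0=0$
if $|x|\le L^{-7/8}$, and $x_0=x$ otherwise. Let $\bar a$ and $\bar g$ be the
values of $\partial_rA$ and $g$ at $(0,x_0,0)$. Let
$S_t=e^{t\bar a\partial_y^2}$.

\begin{lemma}[Quadratic expansion]\label{lem:gauss}
There are an affine function $\ell$ and a number $q$, not depending on $v$,
with $q=\cO(1)$ and $\ell-\bE p(u_t)=\cO(1)$ on $[x-1,x+1]$, such that
\[
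 \Delta_v\mathcal P\Psi(s,u)=\ip{\ell,v}+q\ip{v,1}^2
 +\cO\bigl(mL^{-7/4}+\epsilon^{\alpha/2}\bigr).
\]
The number $q$ is linear in $\Psi$ and equals $1$ for $\Psi=\Q$. When $x_0=0$
it is a function $q(s,u)$ independent of $x$, and $q(0,u_\star)=\E q(s,U_s)$.
\end{lemma}
\begin{proof}
We use the coupling with $\lambda=0$.

\emph{1. Replace the difference by a heat flow.}
Put $\psi_t=S_{t-s}v$ and $Z=D-\psi$. Then $Z$ solves \eqref{eq:lin} from zero,
with $\mathsf e=(\mathsf a-\bar a)\psi$. Flatness gives $|\mathsf c|\le\epsilon$
and $|\mathsf a-\bar a|\le C\epsilon\ip{y-x}$. Since
$\int_s^3\|\psi\|_2^2\,dt\le C$, Lemma~\ref{lem:lin}(i) with weight
$e^{-|\cdot-x|}$ gives
\[
 \E\int_s^3\ip{e^{-2|\cdot-x|},|Z|}\,dt\le C\epsilon .
\]
With weight $e^{4|\cdot-x|}$ the same integral is bounded, by
Corollary~\ref{cor:diff}. By Cauchy--Schwarz,
$\E\int_s^3\|Z\|_x\,dt\le C\epsilon^{1/2}$. Hence $Z_t$ and
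$Y_t=\int_s^t(\mathsf aD-\bar a\psi)\,dr$ are $\epsilon^{1/2}$-small. As
$D_t=\psi_t+\partial_y^2Y_t+M_t$, Lemmas \ref{lem:small} and~\ref{lem:mart}
turn \eqref{eq:basic} into
\begin{equation}\label{eq:heat}
 \Delta_v\mathcal P\Psi(s,u)=\ip{\pi,v}+\bE R(u_t;\psi_t)+\cO(\epsilon^{\alpha/2}),
 \qquad \pi=\bE S_{t-s}p(u_t).
\end{equation}
By \eqref{eq:p2}, both $\partial_y^2\pi$ and $\pi-\bE p(u_t)$ are $\cO(1)$ on
$[x-1,x+1]$. Replacing $\pi$ by its tangent at $x$ costs $\cO(mL^{-2})$.

\emph{2. Reduce to three directions.}
Put $k^0_t=S_t\delta_{x_0}$ and $k^1_t=-\partial_yk^0_t$. On the support of $v$
we have $|y-x_0|^2+s\le CL^{-7/4}$. Taylor expansion of the heat kernel gives,
for $t\in[\frac12,3]$,
\[
 \psi_t=m_0k^0_t+m_1k^1_t+mL^{-7/4}k^2_t,\qquad
 m_0=\ip{v,1},\quad m_1=\ip{v,y-x_0}.
\]
Each $k^i$ solves the heat equation with diffusivity $\bar a$, and
$|k^i_t(y)|\le Ce^{-|y-x|^2/C}$. Only $k^2$ depends on $v$. Write
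$k=(k^0,k^1,k^2)$.

\emph{3. Realize these directions by shifts of the noise.}
Let $\chi(t)$ be $0$ for $t\le\frac12$, $1$ for $t\ge1$, and linear in between.
Put $h=\dot\chi k/\bar g$. For $\sigma\in\R^3$ with $|\sigma|\le1$, let
$u^\sigma$ be the solution from $(s,u)$ driven by $dW+\sigma\cdot h\,dt$. Its
law is that of $u$ under the Cameron--Martin density
\[
 \mathcal E_\sigma=\exp\Bigl(\int\ip{\sigma\cdot h,dW}
 -\tfrac12\int\|\sigma\cdot h\|_2^2\,dt\Bigr).
\]
The process $Z^\sigma=u^\sigma-u-\chi\,\sigma\cdot k$ solves \eqref{eq:lin} from
zero, with
\[
 \mathsf e=(\mathsf a-\bar a)\chi\,\sigma\cdot k,\qquad
 \mathsf b=(g(u^\sigma)-\bar g)\,\sigma\cdot h,\qquad |\mathsf c|\le\epsilon .
\]
Corollary~\ref{cor:diff}(ii) applies to $u^\sigma-u$. Also
\[
 \bE\|(u^\sigma_t)'-u^\sigma_t\|_{x,*}^{1/2}
 =\bE\bigl[\mathcal E_\sigma\|u_t'-u_t\|_{x,*}^{1/2}\bigr]\le Cd^{1/2}.
\]
So the argument of step~1 shows that $Z^\sigma_t$ is $\epsilon^{1/2}$-small.

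\emph{4. Smooth the remainder.}
Let $\zeta$ be an even smooth probability density with compact support in
$\R^3$. Put
$\Psi^\flat_t(u)=\Psi_t(u)-\int\Psi_t(u+\xi\cdot k_t)\zeta(\xi)\,d\xi$. Linear
terms cancel in this expression. Hence for every measure $z$,
\begin{equation}\label{eq:flat}
 \Psi^\flat_t(u+z)=R(u;z)-\int R(u;z+\xi\cdot k_t)\zeta(\xi)\,d\xi .
\end{equation}
By \eqref{eq:flat}, step~3 and Lemma~\ref{lem:small},
\[
 \bE\Psi^\flat_t(u_t+\sigma\cdot k_t)
 =\bE\Psi^\flat_t(u^\sigma_t)+\cO(\epsilon^{\alpha/2})
 =\bE\bigl[\mathcal E_\sigma\Psi^\flat_t(u_t)\bigr]+\cO(\epsilon^{\alpha/2}).
\]
Using \eqref{eq:flat} with $z=\sigma\cdot k_t$ and with $z=0$, we obtain
\begin{equation}\label{eq:f}
\begin{gathered}
 \bE R(u_t;\sigma\cdot k_t)=f(\sigma)+\cO(\epsilon^{\alpha/2}),\\
 f(\sigma)=\bE\int R(u_t;\xi\cdot k_t)
 \bigl[\zeta(\xi-\sigma)-\mathcal E_\sigma\zeta(\xi)\bigr]d\xi .
\end{gathered}
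\end{equation}
Here $f(0)=0$. By \eqref{eq:R} and \eqref{eq:weights}, the derivatives of $f$
up to order three are $\cO(1)$ for $|\sigma|\le1$.

\emph{5. Expand.}
Take $\sigma=(m_0,m_1,mL^{-7/4})$ in \eqref{eq:f}. Setting the last coordinate
to zero costs $\cO(mL^{-7/4})$. Let $f_0$ be defined like $f$, with $k^2$
replaced by zero. It does not depend on $v$. By \eqref{eq:f}, the functions $f$
and $f_0$ differ by $\cO(\epsilon^{\alpha/2})$ at $(m_0,m_1,0)$. Since
$|m_1|\le CmL^{-7/8}$ and $m\le2L^{-3/2}$,
\[
 f_0(m_0,m_1,0)=m_0\partial_0f_0(0)+m_1\partial_1f_0(0)
 +\tfrac12\partial_0^2f_0(0)m_0^2+\cO(mL^{-2}).
\]
Put $q=\frac12\partial_0^2f_0(0)$. Let $\ell$ be the tangent of $\pi$ at $x$,
plus $\partial_0f_0(0)+(y-x_0)\partial_1f_0(0)$. With \eqref{eq:heat} this
proves the expansion.

For $\Psi=\Q$ we have $R(u;z)=\ip{z,1}^2-\ip{z,1}$. Hence
$f_0(\sigma)=\sigma_0^2-\sigma_0$ and $q=1$. The last assertion follows from
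the Markov property. Indeed $k^0$ and $k^1$ do not depend on $(s,x)$ when
$x_0=0$, and $\mathcal E_\sigma$ uses only the noise after time $\frac12$.
\end{proof}

\subsection{Passing to the finer scale}
\begin{proof}[Proof of Proposition~\ref{prop:step}]
Put
$\mathrm{Err}=\Delta_v\mathcal P\Psi(s,u)-\ip{\ell,v}-q\ip{v,1}^2$.
Lemma~\ref{lem:tiny} and the bounds on $\ell$ and $q$ give
$\mathrm{Err}=\cO(m^{3\alpha},m^{3\alpha/2})$. Combine this with
Lemma~\ref{lem:gauss}, using $\min(X,Y)\le X^{1/3}Y^{2/3}$:
\[
 \mathrm{Err}=\cO\bigl(mL^{-7/4}+\epsilon^{\alpha/6}m^{2\alpha},\
 mL^{-7/4}+\epsilon^{\alpha/6}m^{\alpha}\bigr).
\]

Let hats denote zoomed quantities, with $\hat x=Lx$. The measures $v$ under
consideration are those with $\hat v\in B_{\hat x}$. A change of variables
gives
\[
 d\le L^{-1/4}\|\hat w\|_{\hat x,*},\qquad
 V-1\le L^{-1/4}(\hat V-1),\qquad \w\le\hat\w .
\]
By \eqref{eq:zoom} and \eqref{eq:T}, $\mathrm{Err}$ contributes at most
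$C(L^{-1/4}+L^3\epsilon^{\alpha/6})$ to the zoomed seminorm.

Define $q_\star=q(0,u_\star)$. Then $|q_\star|\le C_0$. It remains to bound the
contribution of $(q-q_\star)\Q$. For the second inequality in \eqref{eq:norm},
\[
 |q'-q|\le C\w d^\alpha\le CL^{-\alpha/4}\hat\w\|\hat w\|_{\hat x,*}^\alpha .
\]
For the first, suppose $|x|>L^{-7/8}$. Then $\ip x\le2L^{-1/8}\ip{\hat x}$, so
$|q-q_\star|\le C\w\le CL^{-1/8}\hat\w$. If $|x|\le L^{-7/8}$, then
\[
 |q(s,u)-q_\star|\le\E|q(s,u)-q(s,U_s)|\le CV^\alpha(V-1)^\alpha .
\]
The left side is also at most $CV^\alpha$. So it is at most
$C(V-1)^\alpha\le CL^{-\alpha/4}\hat\w$. Altogether
\[
 \tn{\mathcal T\Psi-q_\star\Q}\le C\bigl(L^{-\alpha/4}+L^3\epsilon^{\alpha/6}\bigr).
\]
Choose $L$ large and then $\epsilon$ small.
\end{proof}

\section{From the comparison to uniqueness in law}
Assume the hypotheses of Theorem~\ref{thm:main}. Changing the sign of $W$ if
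necessary, take $g>0$. For small $\delta$, mollify $g^2$ with uniform error at
most $\delta/2$, and subtract $\delta/2$. This gives Lipschitz functions
$g_\delta>0$ with a common modulus of continuity. After enlarging $\Lambda$,
\begin{equation}\label{eq:sandwich}
 \Lambda^{-2}\le g_\delta^2\le g^2\le g_\delta^2+\delta\le\theta g_\delta^2
 \le\Lambda^2,\qquad \theta=1+\Lambda^2\delta .
\end{equation}
Let $P^\delta_t$ be the semigroup of \eqref{eq:main} with $g_\delta$ in place
of $g$. Let $\mathcal L$ be the class of continuous $F:H\to[-1,1]$ with
$|\Delta_vF|\le\|v\|_1$. By \eqref{eq:L1},
$P^\delta_t\mathcal L\subset\mathcal L$.

\subsection{Uniqueness from a block estimate}
\begin{proposition}[One short block]\label{prop:block}
For all large integers $N$ and $\tau=N^{-2}$,
\[
 \limsup_{\delta\to0}\,\sup\,
 \bigl|\E P^\delta_{2\tau}F(u_\tau)-P^\delta_{3\tau}F(f)\bigr|\le C\tau^2 .
\]
The supremum is over $F\in\mathcal L$, initial states $f$ with
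$\|f\|_\mu\le N^{\mu/2}$, and weak solutions $u$ of \eqref{eq:main} from $f$.
The constant may depend on $a$ and $g$.
\end{proposition}

\begin{proof}[Proof of uniqueness in Theorem~\ref{thm:main}]
Let $u$ be a weak solution with natural filtration $(\mathcal F_t)$. Fix
$0<s<T$ and $F\in\mathcal L$. Put $t_k=s+k\tau$, and let $n$ be the last index
with $t_n\le T-2\tau$. Put $X_k=P^\delta_{T-t_k}F(u_{t_k})$.

By \eqref{eq:holder}, the event $\|u_{t_k}\|_\mu>N^{\mu/2}$ has probability at
most $C\tau^2$. Off this event, apply Proposition~\ref{prop:block} to the
conditional law given $\mathcal F_{t_k}$, with the test
$P^\delta_{T-t_k-3\tau}F$. For $k<n$ we get
\[
 \limsup_{\delta\to0}\E\bigl|\E[X_{k+1}\mid\mathcal F_{t_k}]-X_k\bigr|\le C\tau^2 .
\]
Also $\E|X_n-F(u_T)|\le C\tau^{\mu/2}$ by \eqref{eq:holder}. Summing over $k$
and letting $\tau\to0$ gives
\begin{equation}\label{eq:limit}
 P^\delta_{T-s}F(u_s)\longrightarrow\E[F(u_T)\mid\mathcal F_s]
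 \quad\text{in }L^1(\Omega)\text{ as }\delta\to0 .
\end{equation}
This extends to $s=0$. Indeed, apply it on $[s,T+s]$, use
$|P^\delta_TF(u_s)-P^\delta_TF(u_0)|\le\min(2,\|u_s-u_0\|_1)$, and let $s\to0$.

The class $\mathcal L$ contains nonzero multiples of $\sin\ip{u,\varphi}$ and
$\cos\ip{u,\varphi}$ for smooth $\varphi$, so it determines laws. The semigroup
in \eqref{eq:limit} does not depend on the solution. Induction on the number of
times now identifies all finite-dimensional distributions.
\end{proof}

\subsection{A dilation absorbs a constant factor in the noise}
Fix $N,\tau,f$ as in Proposition~\ref{prop:block}. Let $u^-$ solve
\eqref{eq:main} from $f$ with noise coefficient $g_\delta$. Let $u^+$ solve it
with $\sqrt\theta\,g_\delta$ on $[0,\tau]$ and $g_\delta$ afterwards. By
\eqref{eq:holder}, any solution $z$ from $f$ with noise coefficient bounded by
$\Lambda$ satisfies
\begin{equation}\label{eq:tube}
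 \E\sup_{t\le3\tau}\|z_t-f\|_\infty^p\le C_pN^{-p\mu/2}.
\end{equation}

\begin{lemma}[Dilation]\label{lem:dilation}
Uniformly in $f$ and $t\in[\tau,3\tau]$,
\[
 |\E\Q(u^+_t)-\E\Q(u^-_t)|\le Ce^{-cN}+o(1)\qquad(\delta\to0).
\]
\end{lemma}
\begin{proof}
Total mass is a martingale, so $\E\Q(u^\pm_t)=\Q(f)+\E\Q(u^\pm_t-f)$. Expand
the last term with a fixed partition of unity $(\chi_i)$ whose supports have
length at most $1/10$. It suffices to compare
$\E[\ip{u^\pm_t-f,\chi_i}\ip{u^\pm_t-f,\chi_j}]$ for each pair $i,j$. Choose
the coordinate $y\in[-\frac12,\frac12)$ so that both supports lie in
$[-0.3,0.3]$.

For $r\in\{0.3,0.4\}$ put
\[
 \rho(y)=\chi(y)\bigl(1+e^{N(y-r)}+e^{-N(y+r)}\bigr)^{-1}.
\]
Here the cutoff $\chi$ equals one for $|y|\le r+0.05$ and is supported in
$|y|<r+0.1$. Then $|\rho''|\le CN^2(\rho+e^{-N/20})$. Let $D$ be the difference
of two fields that solve the $g_\delta$ equation with the same noise on
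$(-\frac12,\frac12)$. For $t-s\le3\tau$, Lemma~\ref{lem:lin}(ii) and Gronwall's
inequality give
\begin{equation}\label{eq:local}
 \E\int_{|y|\le r}|D_t|\le C\,\E\int_{|y|\le r+0.1}|D_s|
 +Ce^{-N/20}\sup_{s\le t'\le t}\E\|D_{t'}\|_\infty .
\end{equation}

The field $\check u_t(y)=u^+_{t/\theta^2}(y/\theta)$, $t\le\tau$, solves the
$g_\delta$ equation on $\T_\theta$. Indeed, this dilation leaves the diffusion
term unchanged and divides the noise variance by $\theta$. Couple $\check u$
and $u^-$ so that their noises agree on $(-\frac12,\frac12)$. On this interval,
the initial states differ by $o(1)$. By \eqref{eq:holder}, $\check u_\tau$ and
$u^+_\tau$ also differ there by $o(1)$ in mean. The supremum in
\eqref{eq:local} is at most $CN^{\mu/2}$ by \eqref{eq:tube}. With $r=0.4$ we
obtain a coupling in which
\[
 \E\int_{|y|\le0.4}|u^+_\tau-u^-_\tau|\le Ce^{-cN}+o(1).
\]
Continue both fields after $\tau$ with a common fresh noise, and use
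\eqref{eq:local} with $r=0.3$. The same bound then holds at time $t$ on the
supports of $\chi_i$ and $\chi_j$. The moment bounds \eqref{eq:tube} and
Cauchy--Schwarz finish the proof.
\end{proof}

\subsection{Proof of the block estimate}
\begin{proof}[Proof of Proposition~\ref{prop:block}]
\emph{Split the noise.}
After adjoining an independent white noise and rotating, we can write
\[
 g(u)\,dW=g_\delta(u)\,dW^1+\gamma\,dW^2,\qquad
 \gamma=(g^2-g_\delta^2)^{1/2}(u)\le\sqrt\delta .
\]
Keep $u$ on $[0,\tau]$ and continue it by the $g_\delta$ equation. Put
$\Psi_t=P^\delta_{3\tau-t}F$ for $t\le3\tau$ and $\Psi_t=F$ afterwards. Let
$\cJ$ now denote the average over $[2\tau,3\tau]$. Then
\[
 \cJ_\Psi[u]=\E P^\delta_{2\tau}F(u_\tau),\qquad
 \cJ_\Psi[u^-]=P^\delta_{3\tau}F(f).
\]

\emph{Flatten the coefficients.}
Take $\epsilon$ from Theorem~\ref{thm:convex}. Choose $\varsigma>0$ so that $a$
and every $g_\delta$ oscillate by at most $\epsilon/2$ on intervals of length
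$3\varsigma$. Let $\pi_x$ be the projection of $\R$ onto
$[f(x)-\varsigma,f(x)+\varsigma]$, and put
\[
 \tilde A(x,r)=A(f(x))+\int_{f(x)}^ra(\pi_xz)\,dz,\qquad
 \tilde g(x,r)=g_\delta(\pi_xr).
\]
Define $\tilde u,\tilde u^\pm$ like $u,u^\pm$, with the same noises and the
same $\gamma$, but with $(\tilde A,\tilde g)$ in place of $(A,g_\delta)$. By
pathwise uniqueness, each agrees with the original process until that process
moves a distance $\varsigma$ from $f$. By \eqref{eq:tube}, this happens before
time $3\tau$ with probability $O(N^{-p})$ for every $p$. The total masses are
martingales with bounded brackets. So the tildes change $\cJ_\Psi$ and $\cJ_\Q$
by $O(N^{-p})$ for every $p$.

\emph{Compare.}
If $|x-x'|\le1/N$ and $N$ is large, then
$|f(x)-f(x')|\le N^{-\mu/2}\le\varsigma$. After zooming by $N$, the
$(\tilde A,\tilde g)$ equation is therefore $\epsilon$-flat. For small
$\delta$, so is the equation with noise coefficient
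$(\tilde g^2+\delta1_{\{t\le\tau\}})^{1/2}$. Call its solution
$\tilde u^\circ$.

By \eqref{eq:zoom}, the zoomed $\Psi$ has Lipschitz constant
$N^{-3/2}\le c_0/N$ for large $N$. Corollary~\ref{cor:compare} with
$\bar\gamma=\sqrt\delta$ gives
\[
 \bigl|\cJ_\Psi[\tilde u]-\cJ_\Psi[\tilde u^-]\bigr|
 \le N^3\bigl(\cJ_\Q[\tilde u^\circ]-\cJ_\Q[\tilde u^-]\bigr).
\]
By \eqref{eq:sandwich}, $\tilde u^+$ solves the equation of $\tilde u^\circ$
with an extra noise on $[0,\tau]$. The corollary, applied to that equation,
gives $\cJ_\Q[\tilde u^\circ]\le\cJ_\Q[\tilde u^+]$. Removing the tildes and
using Lemma~\ref{lem:dilation},
\[
 \bigl|\cJ_\Psi[u]-\cJ_\Psi[u^-]\bigr|
 \le N^3\bigl(Ce^{-cN}+o(1)\bigr)+O(N^{-4}).\qedhere
\]
\end{proof}

\subsection{Existence}\label{sec:exist}
Let $u^\delta$ solve the $g_\delta$ equation from $u_0\in C(\T)$. Given
$\varepsilon>0$, choose smooth $f_-\le u_0\le f_+$ within $\varepsilon$ of
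$u_0$. By Corollary~\ref{cor:diff}(i), $u^\delta$ lies between the solutions
from $f_\pm$. So \eqref{eq:holder} gives
\[
 \mathbb P\Bigl(\sup_{t\le s}\|u^\delta_t-u_0\|_\infty>2\varepsilon\Bigr)
 \le C_\varepsilon s^{\mu/2}.
\]
With the second bound in \eqref{eq:holder}, this shows that the $u^\delta$ are
continuous and tight in $C([0,T]\times\T)$. Since $g_\delta\to g$ uniformly,
every limit solves the martingale problem for \eqref{eq:main}. This completes
the proof of Theorem~\ref{thm:main}.

\section{Extensions: local coefficients, measurable drift and stability}
\begin{proof}[Proof of Theorem~\ref{thm:ext}]
(iii) The tightness bounds of Section~\ref{sec:exist} depend only on $\Lambda$,
and are uniform for $u_0$ in a compact subset of $C(\T)$. They pass to the
limit $\delta\to0$. Along a convergent sequence of data, the laws are therefore
tight. Every limit solves the limiting martingale problem, and
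Theorem~\ref{thm:main} identifies it.

(i) Compose the coefficients with the projection onto $K$. The new $a,g$
satisfy Theorem~\ref{thm:main}, and $b/g$ is bounded on each finite time
interval. Girsanov's theorem gives existence.

Conversely, take any solution stopped at $\partial K$, and remove its drift by
Girsanov's theorem. Continue it with the drift-free law for the projected
coefficients, which is a Borel kernel by (iii). The pasted path solves the
drift-free equation, so its law is unique. The Girsanov density is a functional
of the stopped path, because the noise is recovered from that path. Hence the
original stopped law is unique.

(ii) Suppose first that $\|u_0\|_\mu<\infty$. For the projected equations and
large $p$, the factorization estimate for stochastic convolutions
\cite[Chapter~5]{DZ} and \eqref{eq:pathwise} give
\[
 \E\|u\|_{\mu;[0,t]}^p\le C\,\E\|Z\|_{\mu;[0,t]}^p
 \le C(1+\|u_0\|_\mu)^p+C\int_0^t\E\|u_r\|_\infty^p\,dr,\qquad t\le T.
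\]
The constants do not depend on $K$. By Gronwall's inequality, the probability
of touching $\partial K$ before $T$ tends to zero as $K\uparrow\R$. A solution
from continuous data is H\"older at positive times before explosion, by
Lemma~\ref{lem:holder} and Girsanov's theorem. Restarting at small times gives
the general case.
\end{proof}

\appendix
\section{Proofs of the a priori estimates}
\begin{proof}[Proof of Lemma~\ref{lem:lin}]
(i) Take $\rho$ smooth, and use
$\rho\,\partial_x^2F=\partial_x^2(\rho F)-2\partial_x(\rho'F)+\rho''F$. By
It\^o's formula, the drift of $\|\rho D\|_\lambda^2$ is at most
\begin{multline*}
 -2\Lambda^{-1}\|\rho D\|_2^2+2\|\rho D\|_2\|\rho\mathsf e\|_2
 +C\lambda^{-1/2}\|\rho\mathsf c\|_2^2\\
 +C_\lambda\|\rho D\|_\lambda
 \bigl(\|\rho D\|_2+\|\rho\mathsf e\|_2+\|\rho\mathsf b\|_2\bigr).
\end{multline*}
Apply Young's inequality, multiply by $e^{-Ct}$ and stop at $\sigma$. Take
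$\lambda=1$ for the first assertion. For the second, take $\lambda$ large
enough to absorb the term $C_*|D|$.

(ii) This is the usual $L^1$ argument; compare \cite{DGG0}. Let $\chi$ be
supported in $O$ and equal to one near the support of $\rho$. Then $\chi D$
solves a linear equation on the whole circle. Its noise coefficient is
$\mathsf k\,\chi D$ with $\mathsf k$ bounded. Its drift has the additional term
$\chi''\mathsf aD-2\partial_x(\chi'\mathsf aD)$, which vanishes near the
support of $\rho$.

Mollify $\mathsf a$, $\mathsf k$, the sources and the initial state in space,
and keep $n$ Fourier modes of $W$. The solutions $D^n$ of the resulting linear
parabolic equations are smooth in space \cite[Chapter~4]{RL}. By the
computation in (i), they converge to $\chi D$ in $L^2(\omega,t,x)$, and in
$L^2(\Omega;H)$ at each time.

Apply It\^o's formula to $\int\rho\,(\varepsilon^2+|D^n|^2)^{1/2}$. The It\^o
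correction is at most $C_n\varepsilon$. Let $\varepsilon\to0$, and use Kato's
inequality $\operatorname{sgn}(F)F''\le|F|''$ with $F=\mathsf a_nD^n$. This
proves the claim for $D^n$. Let $n\to\infty$, using lower semicontinuity on the
left. The stochastic integrand is $\rho\,\mathsf k_n|D^n|$, which converges in
$L^2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:diff}]
(i) Lemma~\ref{lem:lin}(ii) and Gronwall's inequality give \eqref{eq:L1}. If
$v\ge0$, then $\E\|D_t\|_1\le\ip{v,1}=\E\ip{D_t,1}$, so $D_t\ge0$.

For smooth $\rho$, the martingale
$X_t=\ip{\rho,D_t-v}-\int_s^t\ip{\rho'',\mathsf aD}\,dr$ has bracket
$\int_s^t\|\rho\mathsf c\|_2^2\,dr$. By \eqref{eq:L1},
$\E|X_3|\le C\ip{\rho,|v|}$. Doob's weak inequality gives
$\E\sup|X|^{1/2}\le C\ip{\rho,|v|}^{1/2}$. The Burkholder--Davis--Gundy
inequality then bounds the $\mathsf c$ term of \eqref{eq:frac}. Since
$\|\rho v\|_H\le C\ip{\rho,|v|}$, the $D$ term follows from
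Lemma~\ref{lem:lin}(i) and Lenglart's inequality
\cite[Proposition~IV.4.7]{RY}.

(ii) Lemma~\ref{lem:lin}(ii) gives $\E|D_t|([j,j+1))\le C_ce^{-c|j-x|}$ for
every $c$. For $\rho\asymp e^{-|\cdot-j|}$, the martingale in that lemma has
bounded bracket. So Gronwall's inequality bounds the twelfth moment of
$|D_t|([j,j+1))$ uniformly in $j$. Interpolate and sum over $j$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:holder}]
We compare with the linear equation and use De Giorgi--Nash theory, following
the idea of Otto and Weber \cite{OW2}. The function $w=u-Z$ has mean zero and
solves
\[
 \partial_tw=\partial_x^2\bigl(A(w+Z)-Y\bigr),\qquad Y=Z,\quad w_0=0 .
\]
The $H$ energy estimate gives $\|w\|_{L^2}\le C_T\|Z\|_{L^2}$ in space and
time. The equation persists for $t<0$ if we put $w=0$, $Z=u_0$ and $Y=A(u_0)$
there. So it suffices to prove an interior estimate.

Let $K$ bound the $\mu$-H\"older seminorm of $Z$, and the spatial one of $Y$,
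on a backward parabolic cylinder $Q_r$ with top center $z_0$. Let $\mathcal W$
be the mean-zero spatial primitive of $w$. Let $\mathcal V$ solve the monotone
equation
\[
 \partial_t\mathcal V=\partial_xA\bigl(\partial_x\mathcal V+Z(z_0)\bigr)
 \quad\text{in }Q_r,
\]
with $\mathcal V=\mathcal W$ on the parabolic boundary. Testing with
$\mathcal W-\mathcal V$ shows that the root mean square of
$w-\partial_x\mathcal V$ on $Q_r$ is at most $CKr^\mu$.

Spatial difference quotients of $\mathcal V$ solve uniformly parabolic
equations in divergence form. So $\partial_x\mathcal V$ satisfies the De
Giorgi--Nash estimate with some exponent $\mu_0(\Lambda)>0$
\cite[Chapter~VI]{Lie}. Let $\Omega(r)$ be the root mean square oscillation of
$w$ on $Q_r$. Then
\[
 \Omega(\vartheta r)\le C\vartheta^{\mu_0}\Omega(r)+C\vartheta^{-3/2}Kr^\mu,
 \qquad 0<\vartheta\le\tfrac12 .
\]
Fix $\mu<\min(\mu_0,\frac12)$. Iteration and Campanato's criterion bound the
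interior H\"older norm of $w$ by $C(K+\|w\|_{L^2})$. This proves
\eqref{eq:pathwise}, and also
\[
 \|u\|_{\mu;[s,T]}\le C_{s,T}\bigl(\|Z\|_{\mu;[s/2,T]}+\|Z\|_{L^2}\bigr).
\]
The standard moment bounds for $Z$ give \eqref{eq:holder}.
\end{proof}

\end{document}
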